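\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{introcor}[introthm]{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{defn}[lem]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[lem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bG}{\mathbf{G}}\newcommand{\bB}{\mathbf{B}}\newcommand{\bT}{\mathbf{T}}
\newcommand{\bU}{\mathbf{U}}\newcommand{\bM}{\mathbf{M}}\newcommand{\bN}{\mathbf{N}}
\newcommand{\bY}{\mathbf{Y}}\newcommand{\bV}{\mathbf{V}}\newcommand{\bC}{\mathbf{C}}
\newcommand{\bZ}{\mathbf{Z}}\newcommand{\bH}{\mathbf{H}}
\newcommand{\cS}{\mathcal{S}}\newcommand{\cX}{\mathcal{X}}\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cU}{\mathcal{U}}\newcommand{\cO}{\mathcal{O}}
\newcommand{\fg}{\mathfrak{g}}\newcommand{\fu}{\mathfrak{u}}\newcommand{\fv}{\mathfrak{v}}
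\newcommand{\fy}{\mathfrak{y}}\newcommand{\ft}{\mathfrak{t}}\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\st}{\mathsf{t}}\newcommand{\eps}{\epsilon}
\newcommand{\Ad}{\operatorname{Ad}}\newcommand{\Hess}{\operatorname{Hess}}

\begin{document}

\title[Smooth transfer for Galois symmetric spaces]{Smooth transfer of Kloosterman integrals for $p$-adic Galois symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Kloosterman integral, smooth transfer, spherical Bessel function}
\subjclass[2020]{22E35, 22E50, 11F70}

\begin{abstract}
Let $G$ be a quasi-split reductive group over a $p$-adic field, and let $X$ be the Galois symmetric space attached to $G$ and a quadratic extension. We prove that, up to an explicit transfer factor, $G$ and $X$ have the same Kloosterman integrals. This extends Jacquet's smooth transfer theorem from $GL_n$ to all quasi-split groups, with no condition on $p$ or on ramification. We also prove that the regular Kloosterman integrals are dense. Hence the spaces of Whittaker-equivariant distributions on $G$ and on $X$ are isomorphic.
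\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a finite extension of $\mathbb Q_p$ and $\psi$ a non-trivial character of $F$. Let $E/F$ be a quadratic extension, with conjugation $x\mapsto\bar x$ and quadratic character $\eta$. Let $\bG$ be a connected quasi-split reductive $F$-group, with a pinning $(\bB,\bT,\{e_\alpha\})$ defined over $F$. Write $\bU$ for the unipotent radical of $\bB$, and $\ell:\bU\to\mathbb G_a$ for the sum of the simple root coordinates. Ordinary letters denote $F$-points.

Let $w_0$ be the longest Weyl element. The Gelfand--Kazhdan anti-involution $\tau$ of $\bG$ is defined by $\tau|_\bT=w_0$ and $\tau(e_\alpha)=e_{-w_0\alpha}$. Put
$$X:=\{x\in\bG(E)\mid \bar x=\tau(x)\},\qquad g\cdot x:=g\,x\,\tau(\bar g)\quad(g\in\bG(E)).$$
This is a finite union of Galois symmetric spaces $\bG(E)/H$. The stabilizer of $1$ is the quasi-split group denoted $G^{\mathrm{op}}$ in \cite{Pr}, and the other stabilizers are pure inner forms of it. Every pair $(\bH(E),\bH(F))$ with $\bH$ quasi-split arises in this way. For example, $\bG=GL_n$ gives the invertible Hermitian matrices, and $\bG=U_n$ gives $GL_n(E)/GL_n(F)$.

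For a standard Levi $F$-subgroup $\bM$, let $Z_M$ be its center, $w_M$ its longest Weyl element and $n_M$ the Tits representative of $w_0w_M$. The points $x=n_Mz$ with $z\in Z_M$ lie both in $G$ and in $X$. The \emph{Kloosterman integrals} of Schwartz functions $f\in\cS(G)$ and $f^\dagger\in\cS(X)$ are
\begin{align*}
O(f,x)&:=\int f(u_1x\tau(u_2))\,\psi(\ell(u_1)+\ell(u_2))\,du_1du_2,\\
O(f^\dagger,x)&:=\int f^\dagger(ux\tau(\bar u))\,\psi(\ell(u)+\ell(\bar u))\,du .
\end{align*}
They are taken over $U\times U$ and over $\bU(E)$, modulo the stabilizer of $x$. They are called \emph{regular} if $\bM=\bT$.

Let $\bT_{sc}$ be the preimage of $\bT$ in the simply connected cover of the derived group, and let $\rho:\bT_{sc}\to\mathbb G_m$ be the half sum of the positive roots. A \emph{transfer factor} is a smooth character $\gamma$ of $T$ whose pullback to $T_{sc}$ is $\eta\circ\rho$. One exists whenever the derived group is simply connected, and Remark~\ref{rem:z} reduces the other groups to this case. Fix $\gamma$. We say that $f$ and $f^\dagger$ \emph{match} if
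$$O(f,n_Tt)=\gamma(t)\,O(f^\dagger,n_Tt)\qquad\text{for all }t\in T.$$

\begin{introthm}[see Section \ref{sec:A}]\label{thm:A}
Every $f\in\cS(G)$ matches some $f^\dagger\in\cS(X)$, and every $f^\dagger\in\cS(X)$ matches some $f\in\cS(G)$.
\end{introthm}

Let $\cS^*(G)^\psi$ and $\cS^*(X)^\psi$ be the spaces of distributions that transform under $U\times U$, respectively $\bU(E)$, by the same character as the Kloosterman integrals. The second theorem says that the regular integrals are weakly dense in these spaces, and that the singular integrals match as well.

\begin{introthm}[see Section \ref{sec:B}]\label{thm:B}$ $
\begin{enumerate}[(i)]
\item Let $f$ belong to $\cS(G)$ or to $\cS(X)$. If all regular Kloosterman integrals of $f$ vanish, then $f$ is annihilated by $\cS^*(G)^\psi$, respectively $\cS^*(X)^\psi$.
\item For each $\bM$ there is a constant $b_M\neq0$ such that every matching pair satisfies $O(f,n_Mz)=b_M\gamma(z)O(f^\dagger,n_Mz)$ for all $z\in Z_M$.
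\end{enumerate}
\end{introthm}

\subsection{Applications to spherical Bessel functions}

The Bessel distribution of an irreducible generic representation of $G$ lies in $\cS^*(G)^\psi$. The spherical Bessel distributions of the Galois pairs $(\bG(E),H)$ lie in $\cS^*(X)^\psi$. Aizenbud, Gourevitch and Kemarsky \cite{AGK} proved that, in both cases, the restriction to the open Bruhat cell is a non-zero smooth function. By equivariance it is determined by a function on $T$. In general, we say that an equivariant distribution $D$ \emph{has Bessel function} $j$ if
$$D(f)=\int_Tj(t)\,O(f,n_Tt)\,|2\rho(t)|\,dt$$
for all $f$ supported in the open cell. The theorems above identify the Galois case with the group case.

\begin{introcor}[see Section \ref{sec:B}]\label{cor:C}
There is a unique linear isomorphism
$$\cS^*(G)^\psi\to\cS^*(X)^\psi,\qquad D\mapsto D^\dagger,$$
such that $D(f)=D^\dagger(f^\dagger)$ for all matching pairs. The distribution $D$ has Bessel function $j$ if and only if $D^\dagger$ has Bessel function $\gamma j$.
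\end{introcor}

Thus every spherical Bessel distribution on $X$ descends to a unique equivariant distribution on $G$. Conversely, the Bessel function of every irreducible generic representation of $G$, multiplied by $\gamma$, extends to an equivariant distribution on $X$.

\subsection{Related results}

For $\bG=GL_n$, Theorems \ref{thm:A} and \ref{thm:B} are due to Jacquet \cite{J1,J2}, after work in low rank by Ye \cite{Ye} and Jacquet--Ye \cite{JY}. The Archimedean transfer for $GL_n$ is proved in \cite{AG}. Jacquet's theorem is a basic input in the theory of unitary periods \cite{FLO}. Its proof uses the Fourier transform on the space of matrices, a tool that other groups lack. Relative trace formulas of this kind for general symmetric spaces go back to \cite{JLR}. To our knowledge, smooth transfer for Galois pairs was not known for any other family of unbounded rank, nor for any exceptional group. Density theorems such as Theorem \ref{thm:B}(i) are among the motivations given in \cite{AGK}. Germ expansions of Kloosterman integrals on split groups were recently obtained in \cite{CCL}.

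Several ideas below come from earlier work. The reduction to germs at central points is that of \cite{JY}. In Ng\^o's proof of the fundamental lemma for $GL_n$ \cite{Ngo}, the integral on $X$ is viewed as the twist of the integral on $G$ by an involution, and we take the same view. The phase of our integrals is Rietsch's superpotential \cite{Ri}. Its critical points form the centralizer of a regular nilpotent element, whose relation with the Toda lattice is due to Kostant \cite{Ko2}.

The proof rests on the fact that $\tau$ fixes every critical point, and that the Hessian is non-degenerate in the directions on which $\tau$ acts by $-1$. Passing from $G$ to $X$ therefore changes only a Gauss integral, and the change is $\gamma$. The difficulty is to make this exact and uniform as $t$ tends to the boundary, where different roots degenerate at different rates. We do so by rescaling and by an induction over Levi subgroups in which the phase may be perturbed.

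\section{Preliminaries}

\subsection{Conventions}

\begin{itemize}
\item We write $E=F(\sqrt d)$ and fix a uniformizer $\varpi$ of $F$. Gothic letters denote Lie algebras, $\bZ$ is the center of $\bG$, and $\check\rho$ is the half sum of the positive coroots. The eigenspaces of an involution on a vector space $W$ are $W^\pm$.

\item Levi subgroups are standard and defined over $F$. If $\bM\bN$ is a standard parabolic subgroup, put $\bN^*=\tau(\bN)$. The group $\bM$ inherits a pinning, and the objects attached to it carry a subscript $M$. Note that $\gamma$ is also a transfer factor for $\bM$.

\item $\bY=\bT\bV$ is the Borel subgroup opposite to $\bB$, and $\bV$ is its unipotent radical. We write $\ell$ also for its differential, and extend it by zero on $\fy$ to $\xi\in\fg^*$. The stabilizer of $\xi$ in $\bG$ is $\bC$.

\item $(\cX,\cY,\cU)$ is either $(G,Y,U\times U)$ or $(X,X\cap\bY(E),\bU(E))$. In the first case the action is $(u_1,u_2)g=u_1g\tau(u_2)$. The second triple is an $F$-form of the first. Both carry a homomorphism $\ell:\cU\to F$, namely $\ell(u_1)+\ell(u_2)$ or $\ell(u)+\ell(\bar u)$.

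\item Two functions in $\cS(\cX)$ are \emph{equivalent}, written $\sim$, if they have the same image in the $(\cU,\psi\circ\ell)$-coinvariants. Equivalent functions have the same Kloosterman integrals.

\item On the open cell $\Omega=\bU n_T\bT\bU$ define
$$\Phi(u_1n_Ttu_2)=\ell(u_1)+\ell(u_2),\qquad \st(u_1n_Ttu_2)=t.$$
Both maps are $\tau$-invariant, so on $\cX\cap\Omega$ they take values in $F$ and $T$. For a suitable invariant measure $dx$ on $\cX$,
\begin{equation}\label{eq:push}
\st_*\big(\psi(\Phi)f\,dx\big)=O(f,n_Tt)\,|2\rho(t)|\,dt .
\end{equation}

\item ``For large $\lambda$'' means: for all \emph{squares} $\lambda\in F^\times$ of sufficiently large absolute value.
\end{itemize}

\subsection{Relevant orbits and descent}

A point of $\cX$ is \emph{relevant} if $\ell$ vanishes on its stabilizer in $\cU$. The next two lemmas are standard.

\begin{lem}\label{lem:cells}$ $
\begin{enumerate}[(i)]
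\item The map $(n',m,n)\mapsto n'n_Mmn$ identifies $\bN^*\times\bM\times\bN$ with an open $\bU\times\bU$-invariant subset $\Omega_M\subset\bG$. In these coordinates
$$\tau(n',m,n)=(\tau n,\tau_Mm,\tau n'),\quad \Phi=\ell(n')+\Phi_M(m)+\ell(n),\quad \st=\st_M(m).$$
\item Let $\chi_M$ be the sum of the roots in $\bN$. Then $\chi_M\circ\st$ extends to a regular function $\Delta_M$ on $\bG$, and $\Omega_M=\{\Delta_M\neq0\}$.
\item A point of $\cX$ is relevant if and only if its orbit contains $n_Mz$ for some $\bM$ and $z\in Z_M$.
\end{enumerate}
\end{lem}

\begin{proof}
The Tits representatives satisfy $\tau(n_M)=n_M$, and $\Ad(n_M)e_\alpha=e_{w_0w_M\alpha}$ for the simple roots $\alpha$ of $\bM$; see \cite[\S9.3]{Spr}. So $m\mapsto n_M^{-1}\tau(m)n_M$ agrees with $\tau_M$ on the pinning, and (i) follows. For (ii), take a suitable multiple of the determinant of $\Ad(g):\mathfrak n\to\fg/\tau(\mathfrak m+\mathfrak n)$.

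Relevance can be tested over $\bar F$. Suppose that $\dot wt$ is relevant, where $\dot w$ is a Tits representative. Let $I$ be the set of simple roots $\alpha$ with $w\alpha>0$. The root subgroups in the stabilizer show that $w\alpha$ is simple and $\alpha(t)=1$ for $\alpha\in I$. The first condition forces $w=w_0w_I$. The corresponding cell is $\tau$-stable. If it meets $\cX$ it is therefore Galois stable, and $I$ defines a Levi $F$-subgroup $\bM$. By (i), the orbit then contains a point $n_Mzu$ with $z\in Z_M$ and $u\in\bU_M\cap\cX_M$. Such a $u$ lies in the orbit of $1$, as one sees by taking its square root. The converse follows from (i).
\end{proof}

Put $\cO:=\bigcup_{\bM\neq\bG}\cX\cap\Omega_M$.

\begin{lem}\label{lem:descent}$ $
\begin{enumerate}[(i)]
\item There is a surjection $\cS(\cX\cap\Omega_M)\to\cS(\cX_M)$ which induces an isomorphism on coinvariants, and which carries the Kloosterman integral at $n_Mx$ to the one at $x$.
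\item If $f\in\cS(\cX)$ and $O(f,z)=0$ for all $z\in Z$, then $f$ is equivalent to a function supported in $\cO$.
\end{enumerate}
\end{lem}

\begin{proof}
The normal subgroup $N^*\times N^*$, respectively $\bN^*(E)$, of $\cU$ acts freely on $\cX\cap\Omega_M$ with quotient $\cX_M$. Integration over it against $\psi\circ\ell$ gives (i).

By Lemma \ref{lem:cells}(iii), the relevant points of $\cX\setminus\cO$ form the closed subset $\cU\cdot Z$. The rest of $\cX\setminus\cO$ carries no equivariant distributions, by \cite[\S6]{BZ}. The coinvariants of $\cS(\cU\cdot Z)$ are identified with $\cS(Z)$ by the integrals $O(\cdot,z)$. Since taking coinvariants is exact, (ii) follows.
\end{proof}

\subsection{Oscillatory integrals}\label{ss:osc}

Let $W=W^+\oplus W^-$ be an $F$-vector space with an involution, and put $J(w^++w^-)=w^++\sqrt d\,w^-$. Let $S$ be an invariant power series over $F$, convergent near a point of $W^+$. Then its \emph{twist} $S^\dagger:=S\circ J$ is again such a series. Similarly, an equivariant map $\Psi$ has the twist $J^{-1}\Psi J$, defined over $F$. A change of variables and its twist agree on $W^+$, and have the same Jacobian determinant there.

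\begin{lem}[\cite{We}]\label{lem:weil}
Let $Q$ be a non-degenerate quadratic form on $F^k$. There is $g(Q)\neq0$ such that for every $\phi\in\cS(F^k)$ and large $\lambda$,
$$\int\psi(\lambda Q(v))\phi(v)\,dv=|\lambda|^{-k/2}g(Q)\phi(0).$$
Moreover $g(Q)/g(dQ)=\kappa^k\eta(\det Q)$, where $\kappa$ depends only on $\psi$ and $d$.
\end{lem}

\begin{lem}\label{lem:morse}
Let the involution act on $F^k$ by $-1$, and let $A(w,v)$ be an invariant power series convergent near $0\in W\oplus F^k$. Suppose that the quadratic part $Q$ of $A(0,v)$ is non-degenerate. Then there is an equivariant change of variables $(w,v)\mapsto(w,\tilde v)$ after which $A=A_0(w)+Q(\tilde v)$, with $A_0$ invariant.
\end{lem}

\begin{proof}
Near $0$ the equation $\partial_vA=0$ has a unique solution $v=v(w)$, which is therefore equivariant. Put $v'=v-v(w)$ and $A_0(w)=A(w,v(w))$. Taylor's formula gives $A-A_0={}^tv'Hv'$, where $H(w,v')$ is an invariant symmetric matrix and $H(0)$ is the matrix of $Q$. Take $\tilde v=(H(0)^{-1}H)^{1/2}v'$, using the binomial series.
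\end{proof}

We also use the ordinary stationary phase formula. Suppose that an analytic function $A$ has only non-degenerate critical points $y$ on the support of a Schwartz measure $\mu$ on a $k$-dimensional manifold. Then for large $\lambda$
\begin{equation}\label{eq:stat}
\int\psi(\lambda A)\,\mu=|\lambda|^{-k/2}\sum_y b(y)\,\psi(\lambda A(y)),
\end{equation}
with $b(y)\neq0$ independent of $\lambda$. Indeed, the complement of a neighborhood of the critical points contributes nothing for large $\lambda$, and near each of them one applies the Morse lemma and Lemma \ref{lem:weil}.

\subsection{The regular centralizer}

An invariant form identifies $\xi$ with a regular nilpotent element of $\fv$. By Kostant \cite{Ko1}, $\bC=\bZ\times\exp(\fv^\xi)\subset\bY$ has dimension $\dim\bT$, and $\fg^\xi$ is spanned by the differentials at $\xi$ of the invariant polynomials. Also, $\bU$ acts freely on $\xi+\fb$; see \cite{Ko2}.

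\begin{lem}\label{lem:C}$ $
\begin{enumerate}[(i)]
\item Every point of $\bC$ is relevant and is fixed by $\tau$.
\item $\bC\cap\Omega$ is dense in $\bC$, and $\st:\bC\cap\Omega\to\bT$ is quasi-finite. Hence it is finite \'etale over a dense open subset of $\bT$.
\item For $y\in\bC\cap\Omega$ the restriction of $d\Phi$ to $T_y\bY$ is the pullback of a covector at $\st(y)$. The point $y$ is determined by $\st(y)$ and this covector.
\end{enumerate}
\end{lem}

\begin{proof}
(i) If $ay+ya'=0$ with $a,a'\in\fu$ and $y\in\bC$, apply $\xi$ to $\Ad(y^{-1})a+a'=0$ to get $\ell(a)+\ell(a')=0$. So $y$ is relevant. Since $\tau$ acts on $\ft$ by $w_0$, it fixes $\bZ$ and all invariant polynomials. It also fixes $\xi$, hence $\fg^\xi$ pointwise.

(ii), (iii) A computation in the principal $SL_2$ shows that $\exp(\xi)\in\Omega$, which gives the density. Let $y=u_1n_Ttu_2\in\bC$ and put $\zeta=\Ad(u_2)\xi$. Both $\zeta$ and $\Ad(n_Tt)\zeta=\Ad(u_1^{-1})\xi$ lie in $\xi+\fb$. Hence $\zeta=\xi+h+e(t)$, where $h\in\ft$ and $e(t)$ is a sum of simple root vectors determined by $t$. By freeness, $(t,h)$ determines $u_1$ and $u_2$, and so $y$.

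Since $\zeta$ is nilpotent, the homogeneous invariant polynomials of positive degree vanish at $\zeta$. For fixed $t$ these are equations in $h$ whose leading terms are the Weyl group invariants. So they have finitely many solutions.

Finally, on $T_y\bY$ the form
$$y^{-1}dy=\Ad(y^{-1})(du_1\,u_1^{-1})+\Ad(u_2^{-1})(t^{-1}dt)+u_2^{-1}du_2$$
takes values in $\fy$. Applying $\xi$ gives $d\Phi=-\langle h,t^{-1}dt\rangle$.
\end{proof}

\section{Proof of Theorem \ref{thm:A}}\label{sec:A}

\subsection{Critical points}

The subgroup $\bY$ is $\tau$-stable and transversal to all $\bU\times\bU$-orbits. For $y\in\bY$ and $a\in\fu$ there is a unique $a'\in\fu$ such that $v_a(y):=ay+ya'$ is tangent to $\bY$. Namely, $-a'$ is the $\fu$-component of $\Ad(y^{-1})a$. The vectors $v_a(y)$ are exactly those tangent to both $\bY$ and the orbit of $y$. Put
\begin{equation}\label{eq:m}
m_a(y):=\ell(a)+\ell(a')=\xi(a)-\xi(\Ad(y^{-1})a).
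\end{equation}
On $\Omega$ this is the derivative of $\Phi$ along $v_a$. Both $\xi$ and $\xi\circ\Ad(y^{-1})$ vanish on $\fy$. Therefore all $m_a$ vanish at $y$ if and only if $y\in\bC$.

\begin{lem}\label{lem:nonstat}
Let $y\in\cY\setminus\bC$. Let $S(p,\cdot)=S_p$ be an analytic function near $(0,y)\in F^k\times\cY$ with $S_0=0$. Then there are neighborhoods $P$ of $0$ and $D$ of $y$ with the following property. For every Schwartz measure $\mu$ on $D$, for large $\lambda$ and all $p\in P$,
$$\st_*\big(\psi(\lambda(\Phi+S_p))\mu\big)=0 .$$
\end{lem}

\begin{proof}
There is $a\in\operatorname{Lie}\cU$ with $a\cdot y\in T_y\cY$ and $\ell(a)\neq0$. Indeed, this can be checked over $E$, where it follows from \eqref{eq:m}. Choose a subspace $\mathfrak w\subset\operatorname{Lie}\cU$ mapping isomorphically onto $T_y\cX/T_y\cY$. For small $\nu\in F$ and $y'\in\cY$ near $y$, the inverse function theorem gives
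$$\exp(\nu a)\cdot y'=\exp(w(\nu,y'))\cdot\varphi_\nu(y'),$$
with analytic maps $w$ to $\mathfrak w$ and $\varphi_\nu$ to $\cY$. Here $\varphi_0=\mathrm{id}$ and $\partial_\nu w(0,y)=0$. We have $\st\circ\varphi_\nu=\st$ and $(\Phi+S_p)\circ\varphi_\nu=\Phi+h$, where
$$h(p,\nu,y')=\nu\ell(a)-\ell(w(\nu,y'))+S_p(\varphi_\nu y').$$
The function $h$ is analytic, and $\partial_\nu h(0,0,y)=\ell(a)\neq0$. Choose compact $P$ and $D$ so that $\partial_\nu h(p,0,y')\neq0$ on $P\times D$.

Given $\mu$, choose $\delta>0$ so small that $\varphi_\nu$ preserves $\mu$ and $\partial_\nu h\neq0$ for $|\nu|\le\delta$. Change variables by $\varphi_\nu$ and average over $\nu$. This produces the factor $\int_{|\nu|\le\delta}\psi(\lambda h)\,d\nu$, which vanishes on $P\times D$ for large $\lambda$.
\end{proof}

Now let $y\in C\cap V$. By Lemmas \ref{lem:cells} and \ref{lem:C}(i), $y$ lies in the orbit of some $n_Mz$ with $z\in Z_M$. If $y\neq1$ then $y\notin\bB$, so $\bM\neq\bG$. The $\bM$-coordinate of $y$ in $\Omega_M$ is $z\exp(2a_0)$ with $a_0\in\fu_M$ fixed by $\tau_M$. By the inverse function theorem, each $g\in\bG$ near $y$ is uniquely of the form
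$$g=n'\,n_Mz\,e^{a}\,b\,e^{a}\,n,$$
with $(a,b)\in\fu_M\times\bY_M$ near $(a_0,1)$. Put $r(g)=b$ and $A(g)=\ell(n')+2\ell(a)+\ell(n)$. These maps are given by convergent power series over $F$. The map $r$ intertwines $\tau$ with $\tau_M$, the function $A$ is $\tau$-invariant, and
\begin{equation}\label{eq:desc}
\Phi=\Phi_M\circ r+A,\qquad \st=z\cdot(\st_M\circ r).
\end{equation}
The fiber $r^{-1}(1)$ is an open piece of the orbit of $y$. By transversality, $r|_Y$ is a submersion at $y$. Let $R:=Y\cap r^{-1}(1)$.

\begin{lem}\label{lem:hess}
The point $y$ is critical for $A|_R$. Its Hessian satisfies
$$\Hess(v,v_a(y))=dm_a(v),$$
and has radical $T_yR\cap T_yC$. The quadratic form $Q_y(v):=\frac12\Hess(v,v)$ on $(T_yR)^-$ is non-degenerate.
\end{lem}

\begin{proof}
The vector fields $v_a$ span the tangent spaces of $R$, and on $R$ the derivative of $A$ along $v_a$ is $m_a$. This gives the first two assertions. For $v=yx$ with $x\in\fy$, \eqref{eq:m} gives $dm_a(v)=\xi([x,\Ad(y^{-1})a])$. We have $\xi([\fy,\fy])=0$ and $\Ad(y^{-1})\fu+\fy=\fg$. So $dm_a(v)$ vanishes for all $a$ if and only if $x\in\fg^\xi$, which identifies the radical. By Lemma \ref{lem:C}(i), the radical lies in $(T_yR)^+$. The Hessian is $\tau$-invariant, so the two eigenspaces are orthogonal, and the last assertion follows.
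\end{proof}

If $y\in\Omega$, then $\bM=\bT$, $z=\st(y)$, $A=\Phi$ and $(T_yR)^-=(T_yY)^-$. The next lemma is the source of the transfer factor. It is proved in Appendix \ref{app}.

\begin{lem}\label{lem:det}
The number $\eta(\det Q_y)\,\gamma(\st(y))^{-1}$ does not depend on $y\in C\cap V\cap\Omega$.
\end{lem}

\subsection{Comparison on the slice}

For $h\in\ft(E)$ near $0$ and any $x\in\fv(E)$, put $\iota(h,x)=e^{h/2}e^xe^{h/2}$. The map $\iota$ commutes with $\tau$ and with conjugation. So $\iota$ is a chart on $Y$, and $\iota\circ J$ is a chart on $X\cap\bY(E)$. Both are defined on the same neighborhood of $\fv$ in $\fy=\ft\oplus\fv$. Denote the pullbacks of $\Phi,\st$ under these two charts by $\Phi,\st$ and $\Phi^\dagger,\st^\dagger$. They are defined almost everywhere. We identify $C\cap V$ with $\fv^\xi\subset\fy^+$.

For a Schwartz function $\phi$ on the domain of the charts, and a function $S$ on its support, define finite measures on $T$:
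$$K(\lambda,S,\phi)=\st_*\big(\psi(\lambda(\Phi+S))\phi\,dy\big),\qquad
K^\dagger(\lambda,S,\phi)=\st^\dagger_*\big(\psi(\lambda(\Phi^\dagger+S))\phi\,dy\big).$$

Let $s_\eps=\Ad(\check\rho(\eps))^{-1}$. It multiplies the root spaces of height $-i$ by $\eps^i$, so its action on $\fy$ is polynomial in $\eps$. It commutes with $\tau$, $\iota$ and $J$. We have $\Phi\circ s_\eps=\eps^{-1}\Phi$ and $\st\circ s_\eps=\eps^{2\check\rho}\,\st$. Hence
\begin{equation}\label{eq:scale}
K(\lambda,S,\phi)=|\det{}_{\fy}s_\eps|\cdot(\eps^{2\check\rho})_*K(\lambda/\eps,\ \eps S\circ s_\eps,\ \phi\circ s_\eps),
\end{equation}
and the same holds for $K^\dagger$. If $\eps$ is a square, then $\gamma(\eps^{2\check\rho})=1$. Fix a lattice $\fv_0\subset\fv$ spanned by eigenvectors of $\check\rho$. Put $\fv_k=s_{\varpi^{2k}}\fv_0$ and $\Sigma=\fv_0\setminus\fv_1$. The set $\Sigma$ is compact and does not contain $0$.

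\begin{defn}
An \emph{amplitude pair} is a pair $(\phi,\phi^\dagger)$ of Schwartz functions that agree on $\fy^+$. A \emph{perturbation at} $y\in\fy^+$ is a $\tau$-invariant power series $S(p,\cdot)=S_p$ over $F$, convergent near $(0,y)\in F^k\times\fy$, for some $k\ge0$.

The perturbation is \emph{$c$-balanced} if there are neighborhoods $P$ of $0$ and $D$ of $y$ with the following property. For every amplitude pair supported in $D$, for large $\lambda$ and all $p\in P$,
\begin{equation}\label{eq:bal}
K(\lambda,S_p,\phi)=c\,\gamma\cdot K^\dagger(\lambda,S_p^\dagger,\phi^\dagger).
\end{equation}
The lower bound on $|\lambda|$ may depend on the pair, but not on $p$.
\end{defn}

\begin{prop}\label{prop:main}
There is $c_G\neq0$ such that every perturbation at $0$ is $c_G$-balanced.
\end{prop}

\begin{proof}
We use induction on the semisimple rank. If $\bG=\bT$, then $\tau$ is trivial and $\gamma=1$ near $1$, so $c_T=1$. Assume that $\bG\neq\bT$.

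\smallskip\noindent\emph{Step 1. For each non-zero $y\in\fv^\xi$ there is $c_y\neq0$ such that every perturbation $S$ at $y$ with $S_0=0$ is $c_y$-balanced.}

Let $\bM\neq\bG$, $z$, $r$ and $A$ be attached to $y$ as above. Since $r$ is an equivariant submersion, there are equivariant coordinates $(\sigma,v^+,v^-)$ centered at $y$, in which $\sigma\in\fy_M$ is the map $r$ and $\tau$ acts on $v^\pm$ by $\pm1$. By Lemma \ref{lem:hess} and since $S_0=0$, we may apply Lemma \ref{lem:morse} to $A+S$, with $w=(p,\sigma,v^+)$. After an equivariant change of $v^-$, depending on $p$, \eqref{eq:desc} becomes
$$\Phi+S_p=\Phi_M(\sigma)+A_0(p,\sigma,v^+)+Q_y(v^-),\qquad \st=z\,\st_M(\sigma).$$
These identities also hold for $E$-points near $y$. So in the twisted coordinates
$$\Phi^\dagger+S_p^\dagger=\Phi^\dagger_M(\sigma)+A_0^\dagger(p,\sigma,v^+)+dQ_y(v^-),\qquad \st^\dagger=z\,\st_M^\dagger(\sigma).$$

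Near $(0,y)$ the Jacobians of the two changes of variables have the same constant absolute value. By \S\ref{ss:osc}, an amplitude pair still agrees on the fixed locus in the new coordinates. It now depends on $p$, but in a locally constant way. So only finitely many pairs occur as $p$ ranges over a compact set.

Integrate over $v^-$ by Lemma \ref{lem:weil}. For large $\lambda$ this sets $v^-=0$, and multiplies the two sides by $|\lambda|^{-k/2}g(Q_y)$ and $|\lambda|^{-k/2}g(dQ_y)$, where $k=\dim Q_y$. For fixed $v^+$, the functions $\phi(\cdot,v^+,0)$ and $\phi^\dagger(\cdot,v^+,0)$ form an amplitude pair on $\fy_M$, and again only finitely many pairs occur.

The series $A_0$ is a perturbation at $0\in\fy_M$, with parameter $(p,v^+)$. By induction it is $c_M$-balanced. Choose $P$ and $D$ small enough for this to apply, and integrate the resulting identity over $v^+$. We obtain \eqref{eq:bal} with
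\begin{equation}\label{eq:cy}
c_y=c_M\,\gamma(z)^{-1}\,g(Q_y)/g(dQ_y),
\end{equation}
which does not depend on $S$.

\smallskip\noindent\emph{Step 2. The constant $c_y$ does not depend on $y$.}

For $y$ in the open cell, \eqref{eq:cy} and Lemma \ref{lem:weil} give
$$c_y=\kappa^{\dim\fy^-}\eta(\det Q_y)\,\gamma(\st(y))^{-1}.$$
By Lemma \ref{lem:det} this is a constant, which we call $c_G$.

Let $y\in\fv^\xi$ be any non-zero point, and let $D$ be the neighborhood given by Step 1 for $S=0$. By Lemma \ref{lem:C}(ii) and invariance under $\bZ$, the set $D$ contains a point $y_1\in\fv^\xi$ of the open cell at which $\st|_\bC$ is \'etale. By Lemma \ref{lem:hess}, $y_1$ is a non-degenerate critical point of $\Phi$ on the fiber of $\st$. Let $\phi=\phi^\dagger$ be the indicator of a small ball around $y_1$. By \eqref{eq:stat}, the locally constant density of $K(\lambda,0,\phi)$ is non-zero at $\st(y_1)$ for large $\lambda$. The identity \eqref{eq:bal} holds for this pair both with $c_y$ and with $c_{y_1}=c_G$. Hence $c_y=c_G$.

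\smallskip\noindent\emph{Step 3. Every perturbation $S$ at $0$ is $c_G$-balanced.}

Put $\tilde S_{p,\eps}=\eps\,S_p\circ s_\eps$, and regard $(p,\eps)$ as the parameter. Both $\tilde S$ and its twist are analytic near $\{(0,0)\}\times\Sigma$, and vanish for $\eps=0$.

Let $y\in\Sigma$. If $y\in\fv^\xi$, then $\tilde S$ is $c_G$-balanced at $y$ by Steps 1 and 2. Otherwise neither $\iota(y)$ nor $\iota(Jy)$ lies in $\bC$, because $\tau$ fixes $\bC$ pointwise. Then Lemma \ref{lem:nonstat} shows that both sides of \eqref{eq:bal} for $\tilde S$ vanish, for amplitudes supported near $y$ and large $\lambda$.

Multiplication by the indicator of a compact open set preserves amplitude pairs. So the compactness of $\Sigma$ gives a lattice $\fa\subset\ft$, a neighborhood $P$ of $0$ and an integer $k_0\geq0$ with the following property. For every amplitude pair supported in $\fa\times\Sigma$ and large $\lambda$, the identity \eqref{eq:bal} holds with $c_G$ and $\tilde S_{p,\eps}$, for all $p\in P$ and $|\eps|\le|\varpi|^{2k_0}$.

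Let $(\phi,\phi^\dagger)$ be supported in $D:=\fa\oplus\fv_{k_0}$. Up to a null set, $D$ is the disjoint union of the shells $\fa\times s_\eps\Sigma$, where $\eps=\varpi^{2k}$ and $k\ge k_0$. By local constancy, the restriction of $(\phi\circ s_\eps,\phi^\dagger\circ s_\eps)$ to $\fa\times\Sigma$ is independent of $k$ for large $k$. So only finitely many pairs arise. Also $|\lambda/\eps|\ge|\lambda|$. By \eqref{eq:scale}, for large $\lambda$ the identity \eqref{eq:bal} therefore holds on all the shells at once. The sum over the shells converges in total variation, which completes the proof.
\end{proof}

\subsection{End of the proof}

For $z\in Z$ and $f\in\cS(\cX)$, put $f^z(x)=f(z^{-1}x)$. Consider lattices $L=\fa\oplus\fv_k\subset\fy$. We call $L$ \emph{small} if $\fa$ is sufficiently small and $k$ is sufficiently large in terms of $\fa$. Let $Z_L=\exp(\fa\cap\mathfrak z)$, a compact open subgroup of $Z$.

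\begin{cor}\label{cor:basic}
For small $L$ there are $f_L\in\cS(G)$ and $f_L^\dagger\in\cS(X)$ such that:
\begin{enumerate}[(i)]
\item $O(f_L,n_Tt)\,|2\rho(t)|\,dt=K(1,0,1_L)$;
\item $f_L^z$ matches $c_G\gamma(z)^{-1}(f_L^\dagger)^z$ for every $z\in Z$;
\item on $Z$, the functions $O(f_L,\cdot)$ and $O(f_L^\dagger,\cdot)$ are positive multiples of $1_{Z_L}$.
\end{enumerate}
\end{cor}

\begin{proof}
Apply Proposition \ref{prop:main} with $S=0$ and $\phi=\phi^\dagger=1_{\fa\oplus\fv_{k_0}}$. Then rescale by \eqref{eq:scale}. This gives $K(1,0,1_L)=c_G\gamma K^\dagger(1,0,1_L)$ for small $L$.

Let $\cU_0\subset\cU$ be a compact open subgroup on which $\psi\circ\ell$ is trivial, and give it volume $1$. Push the measure $1_{\cU_0}du\otimes1_Ldy$ forward along the submersion $\cU\times\cY\to\cX$. The result is $f_L\,dx$, respectively $f_L^\dagger\,dx$, for a non-negative $Z_L$-invariant Schwartz function. Now (i) and (ii) follow from \eqref{eq:push}.

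The orbit of $z\in Z$ meets $\cY$ only in $z$. So it meets the support of our function in $\cU_0\cdot z$ if $z\in Z_L$, and not at all otherwise. This gives (iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
We use induction on the semisimple rank. If $\bG=\bT$, then $X=T$ and the assertion is clear. Otherwise let $f\in\cS(G)$. The function $O(f,\cdot)$ on $Z$ is a Schwartz function, so it is $Z_L$-invariant for small $L$. By Corollary \ref{cor:basic}(iii) and Lemma \ref{lem:descent}(ii),
\begin{equation}\label{eq:dec}
f\sim\sum_ia_if_L^{z_i}+f_1,
\end{equation}
where the finitely many $z_i\in Z$ are distinct modulo $Z_L$, and $f_1\in\cS(\cO)$.

Each $f_L^{z_i}$ has a matching function by Corollary \ref{cor:basic}(ii). The function $f_1$ is a sum of functions supported in the sets $\Omega_M$ with $\bM\neq\bG$. These have matching functions by Lemma \ref{lem:descent}(i) and the induction hypothesis. The same argument, with $f_L^\dagger$ in place of $f_L$, applies to a function on $X$.
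\end{proof}

\section{Proof of Theorem \ref{thm:B} and Corollary \ref{cor:C}}\label{sec:B}

Suppose that $\bG\neq\bT$. For $t\in T$ put
$$\|t\|:=\max_{\bM\neq\bG}|\chi_M(t)|^{1/\langle\chi_M,2\check\rho\rangle},\qquad\text{so that}\quad\|\eps^{2\check\rho}t\|=|\eps|\,\|t\|.$$
By Lemma \ref{lem:cells}(ii), $\|\st\|$ is bounded away from $0$ on compact subsets of $\cO$. So the regular integrals of a function in $\cS(\cO)$ vanish when $\|t\|$ is small.

\begin{lem}\label{lem:indep}
Let $L$ be small, and let $z_1,\dots,z_n\in Z$ be distinct modulo $Z_L$. Suppose that $\sum_ia_iO(f_L^{z_i},n_Tt)=0$ whenever $\|t\|$ is small enough. Then all $a_i$ vanish. The same holds for $f_L^\dagger$.
\end{lem}

\begin{proof}
By Corollary \ref{cor:basic}(ii) it is enough to treat $f_L$, and by symmetry it is enough to show that $a_1=0$. Write $L=\fa\oplus\fv_{k_1}$.

Let $y\in\Sigma$. If $y\in\fv^\xi$, then $y$ has a compact neighborhood inside $\cO$. Otherwise, by Lemma \ref{lem:nonstat}, a neighborhood of $y$ contributes nothing to $K(\lambda,0,\cdot)$ for large $\lambda$. So for small $\fa$ there is $\delta>0$ such that $K(\lambda,0,1_{\fa\times\Sigma})$ is supported in $\{\|t\|\ge\delta\}$ for large $\lambda$. By \eqref{eq:scale}, and since $L$ is small, it follows that for $k\geq k_1$
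\begin{equation}\label{eq:supp}
K(1,0,1_{\fa\times(\fv_k\setminus\fv_{k+1})})\ \text{ is supported in }\ \{\|t\|\ge\delta|\varpi|^{2k}\}.
\end{equation}

By Lemma \ref{lem:C}(ii), we can choose $y_1\in C\cap z_1Z_LV\cap\Omega$ so that $\bC\cap\Omega\to\bT$ is finite \'etale near $t:=\st(y_1)$. Let $y_1,\dots,y_m$ be the points of $C$ above $t$. They vary analytically with $t$. By Lemma \ref{lem:C}(iii), the functions $t\mapsto\Phi(y_l)$ have pairwise distinct differentials. After moving $t$ slightly, we may therefore assume that the values $\Phi(y_l)$ are pairwise distinct.

Let $\eps$ be a small square with $|\eps|=|\varpi|^{2k}$. We evaluate our relation at $\eps^{2\check\rho}t$. By Corollary \ref{cor:basic}(i), we need the density of $K(1,0,1_L)$ at the points $\eps^{2\check\rho}z_i^{-1}t$. By \eqref{eq:supp}, this density does not change if we replace $L$ by $\fa\oplus\fv_{k-N}$, where $N$ is large and independent of $\eps$. By \eqref{eq:scale}, it is then the density of $K(\eps^{-1},0,1_{\fa\oplus\fv_{-N}})$ at $z_i^{-1}t$, times a positive factor independent of $i$.

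The last density is the integral of $\psi(\Phi/\eps)$ over a fixed compact open subset of a fiber of $\st|_Y$; compactness holds because unipotent orbits are closed. For large $N$ its critical points are the $z_i^{-1}y_l$ with $y_l\in z_iZ_LV$. They are non-degenerate by Lemma \ref{lem:hess}. Each $y_l$ occurs for at most one $i$, and $\Phi$ is $Z$-invariant. So \eqref{eq:stat} turns our relation into
$$\sum_{l=1}^m b_l\,\psi(\lambda\Phi(y_l))=0\qquad\text{for large }\lambda=\eps^{-1}.$$
Here the $b_l$ do not depend on $\lambda$, and $b_1$ is a non-zero multiple of $a_1$. The set of large squares contains cosets of arbitrarily large lattices in $F$. On a large lattice the characters $\lambda\mapsto\psi(\lambda\Phi(y_l))$ are distinct, hence linearly independent. Thus $b_1=0$, and so $a_1=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Both parts are clear if $\bG=\bT$, so we assume that $\bG\ne\bT$.

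(i) We prove $f\sim0$ by induction on the semisimple rank. Decompose $f$ as in \eqref{eq:dec}, using $f_L^\dagger$ if $\cX=X$. By Lemma \ref{lem:indep} all $a_i$ vanish, so we may assume that $f\in\cS(\cO)$.

Order the proper Levi subgroups. Let $\cO_M\subset\cO$ be the set where $\bM$ is the first of them for which $|\Delta_M|$ is maximal. These sets are $\cU$-invariant and open, they partition $\cO$, and $\cO_M\subset\Omega_M$. The regular integrals of $1_{\cO_M}f$ vanish. By Lemma \ref{lem:descent}(i) and induction, $1_{\cO_M}f\sim0$ for each $\bM$.

(ii) Multiplying $f$ and $f^\dagger$ by the indicator of $\{|\Delta_M|=|\Delta_M(n_Mz)|\}$ preserves matching, and does not change the integrals at $n_Mz$. By Lemma \ref{lem:descent}(i) we are thus reduced to the case $\bM=\bG$.

Decompose $f$ and $f^\dagger$ as in \eqref{eq:dec}, with the same small $L$, the same $z_i$, and coefficients $a_i$ and $a_i^\dagger$. Corollary \ref{cor:basic}(ii) and Lemma \ref{lem:indep} give $a_i^\dagger=c_G\gamma(z_i)^{-1}a_i$. By Corollary \ref{cor:basic}(iii), we get $O(f,z)=b(L)\gamma(z)O(f^\dagger,z)$, where $b(L)\neq0$ does not depend on the pair. Applying this to one fixed pair with $O(f,1)\neq0$ shows that $b(L)$ is the same for all small $L$.
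\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:C}]
By Theorem \ref{thm:B}(i), the regular integrals embed the coinvariants of $\cS(G)$ and of $\cS(X)$ in the space of functions on $T$. By Theorem \ref{thm:A}, multiplication by $\gamma$ identifies the two images. Dualizing gives the isomorphism. By Lemma \ref{lem:descent}(i) with $\bM=\bT$, a function supported in one open cell matches a function supported in the other. This gives the assertion on Bessel functions.
\end{proof}

\begin{rem}\label{rem:z}
Let $\bG$ be any connected quasi-split reductive group. Choose a central extension $\tilde\bG$ of $\bG$ by an induced torus $\bZ_1$, with simply connected derived group. It has a transfer factor $\gamma$. Since $\tau$ is trivial on $\bZ_1$ and $H^1(F,\bZ_1)=1$, the maps $\tilde G\to G$ and $\tilde X\to X$ are $Z_1$-torsors. Integrating Theorem \ref{thm:A} for $\tilde\bG$ over $Z_1$ gives the transfer between $\cS(G)$ and the Schwartz sections of the line bundle on $X$ defined by $\gamma|_{Z_1}$.
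\end{rem}

\begin{rem}
One expects Corollary \ref{cor:C} to send the Bessel distribution of a generic representation of $G$ to a spherical Bessel distribution of its base change, as happens for $GL_n$ \cite{FLO}. We do not prove this. Nor do we prove the fundamental lemma, which says that the unramified basic functions match, and which a global comparison of trace formulas would also require.
\end{rem}

\appendix
\section{Proof of Lemma \ref{lem:det}}\label{app}

Since $y$ lifts to the simply connected cover of the derived group, and $Q_y$ does not change, we may assume that $\bG$ is semisimple and simply connected. It is enough to show that, in suitable bases defined over $F$, the product $\det Q_y\cdot\rho(\st(y))$ does not depend on $y$.

Write $y=c^2$ with $c\in C\cap V$, and identify $\fg$ with $T_yG$ by $x\mapsto cxc$. This identification is $\tau$-equivariant, and takes $\fy^-$ to $(T_yY)^-$. For $g\in\bG$ define
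$$L_g:\fu\to\fg^-,\qquad L_g(a)=(1-\tau)\Ad(g^{-1})a .$$
Then $L_c(a)$ corresponds to the tangent vector $ay-y\tau(a)$. The group $\bU\times\bU$ acts freely on $\Omega$, and its orbits are the fibers of $\st$. Since $\st$ is $\tau$-invariant, every vector in $\fg^-$ is tangent to the orbit of $y$. Hence $L_c$ is an isomorphism. Moreover, $x\in\fy^-$ corresponds to $v_a(y)$ with $a=L_c^{-1}x$. By Lemma \ref{lem:hess} and \eqref{eq:m},
\begin{equation}\label{eq:H}
\Hess(x',x)=\xi\big([x',\Ad(c^{-1})L_c^{-1}x]\big)\qquad(x,x'\in\fy^-).
\end{equation}

Since $\xi([\fy,\fy])=0$, there is a well-defined linear map, independent of $y$,
$$\Lambda:\fg/\fy\to(\fg^-/\fy^-)\oplus(\fy^-)^*,\qquad \Lambda(x)=\big((1-\tau)x,\ \xi([\,\cdot\,,x])\big).$$
Consider $\Lambda\circ\Ad(c^{-1})\circ L_c^{-1}$, defined on $\fg^-$. Its first component is the projection to $\fg^-/\fy^-$. By \eqref{eq:H}, its second component restricts to the Hessian on $\fy^-$. So its determinant is a fixed multiple of $\det Q_y$. On the other hand, $\Ad(c^{-1})$ is unipotent on $\fg/\fy\cong\fu$. Therefore $\det Q_y\cdot\det L_c$ does not depend on $y$.

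It remains to show that $\det L_c$ is a constant multiple of $\rho(\st(y))$. Let $\mathbf K=\{k\in\bG\mid k\tau(k)=1\}$. This is the fixed group of an involution of a simply connected group, so it is connected and reductive \cite[\S8]{St}. It thus acts on its Lie algebra $\fg^-$ with determinant $1$. Consequently the two functions
$$g\mapsto\det L_g\qquad\text{and}\qquad g\mapsto\rho\big(\st(g\tau(g))\big)$$
are right $\mathbf K$-invariant. Under left translation by $b\in\bB$, both are multiplied by $(2\rho)(b)^{-1}$.

Over $\bar F$, the group $\bB$ acts transitively on the $\tau$-fixed points $un_Tt\tau(u)$ of $\Omega$. So $\{g\mid g\tau(g)\in\Omega\}$ is a single $(\bB,\mathbf K)$-double coset, and the two functions are proportional on it. Since $c\tau(c)=y$, the lemma follows. \qed

\end{document}
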